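\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{{\rm i}}
\newcommand{\di}{{\rm d}}
\newcommand{\tth}{\mathtt h}
\newcommand{\kk}{\mathsf k}
\newcommand{\uu}{\mathsf u}
\newcommand{\sS}{\mathsf S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Id}{{\rm Id}}
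\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\bf Quasi-periodic and almost periodic\\ $3d$ gravity-capillary Stokes waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that superpositions of arbitrarily many oblique plane waves with a common speed persist as exact solutions of the $3d$ gravity-capillary water waves equations. This holds for every positive gravity and surface tension, every finite or infinite depth, every speed above the minimal phase speed and every small choice of the amplitudes, for a set of wavelengths of asymptotically full measure. The surfaces are analytic, quasi-periodic in space and time, and have no spatial period. We also construct almost periodic waves with {\it infinitely many} rationally independent frequencies. The proof is a multiscale analysis of small divisors in which the wavelengths are the only parameters.
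\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The nonlinear theory of traveling water waves begins with the $2d$ periodic waves of Stokes \cite{St}. Their best understood $3d$ relatives are doubly periodic. With surface tension these were first obtained by Reeder-Shinbrot \cite{RS} from two plane waves; see \cite{HTW} for a global continuation and \cite{IP} for pure gravity. Superpositions of three or more plane waves are the subject of Craig-Nicholls \cite{CN} and of Barbieri-Berti-Mazzucchelli \cite{BBM}, who count them by equivariant variational methods.

All these works fix a lattice of periods. The plane waves of a given speed have their wave vectors on a curve, and only the finitely many points of the curve on the dual lattice can be used. However, three points chosen at random on the curve belong to no lattice. A typical superposition of linear waves is thus quasi-periodic, and it lies outside the periodic theory.

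Spatially quasi-periodic gravity-capillary waves are known when the quasi-periodicity is confined to one direction. For $2d$ fluids they were constructed in finite depth by Iooss-Kirchg\"assner \cite{IK}, studied asymptotically in \cite{BD} and computed in \cite{WZ}. Recently He-Xiao-Cao \cite{HXC} proved their existence in infinite depth, with the two wave numbers $1$ and $\sqrt2$, in response to a question of Berti. Groves-Mielke \cite{GM} treat $3d$ waves in finite depth which are periodic in the transverse direction.

In a different line of work, KAM theory gives waves which are periodic in space and quasi-periodic in time: see \cite{BFM,FG} in $2d$ and Feola-Montalto-Terracina \cite{FMT} for $3d$ pure gravity waves. The corresponding $3d$ problem with surface tension is recorded as open in \cite{BBM}.

In this paper we dispense with the lattice. Our main results, Theorems \ref{thm:qp} and \ref{thm:ap}, can be summarized as follows.
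\begin{quote}
\emph{For all values of the physical parameters, most small superpositions of finitely many plane waves with the same speed are the leading term of an exact $3d$ gravity-capillary wave. There are also exact waves made of infinitely many independent plane waves.}
\end{quote}
We know of no earlier existence result for irrotational water waves that are quasi-periodic with no period in any horizontal direction, or that have infinitely many independent frequencies.

The method belongs to the tradition of Craig-Wayne \cite{CW} and Bourgain \cite{B1,B2}; the use of exactly solved truncations is as in Berti-Bolle \cite{BB}. Cartan estimates and semi-algebraic elimination of multiple resonances come from Bourgain-Goldstein-Schlag \cite{BGS} and Bourgain \cite{B2,B3}. W.-M.~Wang \cite{W} used them to find space quasi-periodic standing waves of semilinear Schr\"odinger equations. For quasipatterns of the Swift-Hohenberg equation see \cite{BIS}. Part \ref{part:I} proves the versions of these tools that we need, and Part \ref{part:II} constructs the waves.

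\subsection{Formulation of the problem}

An ideal irrotational fluid fills the region $-\tth<y<\eta$ over $x\in\R^2$, with depth $\tth\in(0,\infty]$, gravity $g>0$ and surface tension $\kappa>0$. A {\it Stokes wave} with speed $c\in\R^2$ is a motion with surface $\eta(x-ct)$ and velocity potential $\Phi(x-ct,y)$, where $\eta$ and $\nabla_{x,y}\Phi$ are bounded. No periodicity is required. The equations are
\begin{equation}\label{WW}
\begin{cases}
\Delta_{x,y}\Phi=0 & -\tth<y<\eta\,,\\
\partial_y\Phi=0 & y=-\tth\,,\\
\partial_y\Phi-\nabla\eta\cdot\nabla_x\Phi=-c\cdot\nabla\eta & y=\eta\,,\\
-c\cdot\nabla_x\Phi+\frac12|\nabla_{x,y}\Phi|^2+g\eta=\kappa\,{\rm div}\Big(\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\Big) & y=\eta\,.
\end{cases}
\end{equation}
If $\tth=\infty$ the second line is replaced by $\nabla_{x,y}\Phi\to0$ as $y\to-\infty$.
\\[1mm]
{\bf The resonant curve.} The dispersion relation and the minimal phase speed are
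$$
\omega(r):=\sqrt{(g+\kappa r^2)\,r\tanh(\tth r)}\,,\qquad c_{\min}:=\inf_{r>0}\omega(r)/r\,,
$$
with $\tanh(\tth r):=1$ if $\tth=\infty$. The linear plane waves of speed $c$ have wave vectors in $\pm\cV$, where $\cV:=\{\xi\neq0\ |\ \omega(|\xi|)=c\cdot\xi\}$. Throughout we assume
\begin{equation}\label{speed}
|c|>c_{\min}\,,
\end{equation}
and we rotate the axes so that $c=(|c|,0)$. The set $I:=\{s\neq0\ |\ \omega(|s|)<|c||s|\}\subset\R$ is open, bounded and non-empty. The part of $\cV$ off the axis $\R c$ is parametrized by the signed wave number $s\in I$:
\begin{equation}\label{curve}
\kk(s):=\Big(\frac{\omega(|s|)}{|c|}\,,\ {\rm sign}(s)\sqrt{s^2-\frac{\omega(|s|)^2}{|c|^2}}\,\Big)\,.
\end{equation}
{\bf Notation.} For $K=(k_1,\dots,k_\nu)$ with $k_i\in\R^2$ and $\ell\in\Z^\nu$ we write $K\ell:=\sum_i\ell_ik_i$ and $|\ell|:=\max_i|\ell_i|$. The canonical basis of $\Z^\nu$ is $(e_i)$. The Lebesgue measure of $E$ is $|E|$.

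\subsection{Main results}

\begin{theorem}\label{thm:qp}{\bf (Quasi-periodic $3d$ Stokes waves)}
Assume \eqref{speed}, and let $\nu\geq3$ and $\delta>0$. There are $\varepsilon,C>0$ such that, for every $a\in(\R\setminus\{0\})^\nu$ with $|a|\le\varepsilon$, there is a compact set $\cG\subset I^\nu$ with $|I^\nu\setminus\cG|<\delta$ and the following property.

For every $s\in\cG$ there are wave vectors $K=(k_1,\dots,k_\nu)$ and real coefficients $\eta_\ell$ with
$$
|k_i|=|s_i|\,,\qquad |k_i-\kk(s_i)|\le C|a|^2\,,\qquad \sum_{\ell\neq\pm e_1,\dots,\pm e_\nu}e^{|\ell|}|\eta_\ell|\le C|a|^2\,,
$$
such that, for all phases $\vartheta\in\T^\nu$,
\begin{equation}\label{eta}
\eta(x)=\sum_i a_i\cos(k_i\cdot x+\vartheta_i)+\sum_{\ell\neq\pm e_1,\pm e_2,\dots}\eta_\ell\cos(K\ell\cdot x+\ell\cdot\vartheta)
\end{equation}
is the surface of a Stokes wave with speed $c$. The time frequencies $c\cdot k_i$ are Diophantine,
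$$
|c\cdot K\ell|\geq C^{-1}|\ell|^{-\nu-1}\qquad\forall\ell\in\Z^\nu\setminus\{0\}\,,
$$
and $\eta$ is invariant under no non-zero translation of $\R^2$.
\end{theorem}

\begin{theorem}\label{thm:ap}{\bf (Almost periodic $3d$ Stokes waves)}
Assume \eqref{speed} and let $\varepsilon>0$. There are amplitudes $a_i>0$ and a bounded sequence of wave vectors $k_i$, $i=1,2,\dots$, with
$$
\sum_i a_i\le\varepsilon\,,\qquad k_1\not\parallel k_2\,,\qquad (c\cdot k_i)_{i\geq1}\ \text{ rationally independent}\,,
$$
and real coefficients $\eta_\ell$ with $\sum|\eta_\ell|\le\varepsilon\sum a_i$, such that for all phases \eqref{eta} is the $C^\infty$ surface of a Stokes wave with speed $c$. Here $\ell\neq\pm e_i$ runs over the finitely supported integer sequences.
\end{theorem}

Theorem \ref{thm:qp} shows that general steady linear wave fields are visible in the nonlinear problem.

\begin{corollary}\label{cor}{\bf (Linear wave fields)}
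Let $\mu$ be a finite complex measure on $I$. There are Stokes waves $\eta_n$ with speed $c$ and numbers $\varepsilon_n\to0$ such that $\eta_n/\varepsilon_n$ is uniformly bounded and converges locally uniformly to ${\rm Re}\int_Ie^{\im\kk(s)\cdot x}\,\di\mu(s)$.
\end{corollary}

We add some comments.
\begin{itemize}
\item[(i)] {\bf (Parameters)} No value of $g,\kappa,\tth$ is excluded, and the speed and the amplitudes are prescribed exactly. Assumption \eqref{speed} cannot be weakened: without it $\cV$ contains no vector oblique to $c$.
\item[(ii)] {\bf (Comparison with periodic waves)} In \cite{CN,BBM} three or more wave vectors occur only if the lattice is exceptional for the speed, and the amplitudes are selected by a critical point argument. Here the wave vectors are typical and the amplitudes are free. The price is a small divisor problem, because the vectors $K\ell$ accumulate on $\cV$.
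\item[(iii)] {\bf (What remains open)} Our solutions are quasi-periodic traveling waves $\breve\eta\big((k_i\cdot x-\omega_it)_i\big)$, with $\omega_i=c\cdot k_i$. Unlike those of \cite{BFM,FG,FMT}, they are steady in a moving frame and are not periodic in space. We do not settle the existence of unsteady quasi-periodic $3d$ gravity-capillary waves on a fixed torus.
\end{itemize}

\subsection{Ideas of the proof}

{\bf A bounded perturbation.} We flatten the domain and keep the velocity near the surface as an unknown. The equations then become a Fourier multiplier plus a nonlinearity that loses no derivatives (Section \ref{sec:eq}). Thanks to surface tension, the multiplier degenerates only on the bounded curves $\pm\cV$.
\\[1mm]
{\bf Singular sets.} Near a site $\ell\in\Z^\nu$ the linearized operator depends only on $\xi=K\ell\in\R^2$. We show by induction that the set of $\xi$ where its restrictions to cubes are badly invertible has sub-exponentially small area. The multipliers are not smooth at $\xi=0$, where the $K\ell$ also accumulate. They are however analytic in polar coordinates, so near these points we apply Cartan's estimate on thin sectors.
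\\[1mm]
{\bf Moving the wavelengths.} Each $k_i$ has only one degree of freedom. But if $K\ell$ is near $\pm\cV$ and $\ell$ is large, at least two entries of $\ell$ are large. Since $\cV$ is curved, $s\mapsto K\ell$ then expands in both directions of the plane. This lets us exclude resonances by removing few parameters $s$ (Sections \ref{sec:semi} and \ref{sec:cont}).
\\[1mm]
{\bf Adding wave vectors.} The iteration is a continuation result in the amplitudes, which are allowed to vanish. A mode of zero amplitude is a linear wave riding on the nonlinear one. Two such modes do not interact, so we can duplicate one, switch on the first copy, and keep the second for the next step (Section \ref{sec:ap}).

\part{Semi-algebraic sets and Green functions}\label{part:I}

In this part the constants $C$ depend only on $\nu$.

\section{Elimination of parameters}\label{sec:semi}

A set has {\it complexity at most} $D\geq2$ if it is a Boolean combination of sign conditions on at most $D$ real polynomials of degree at most $D$. The number of variables will always be bounded in terms of $\nu$. We use two standard facts \cite[Chapters 7, 11, 14]{BPR}.
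\begin{itemize}
\item[(A1)] A set defined by a first order formula of fixed length from sets of complexity at most $D$ has complexity at most $D^C$.
\item[(A2)] A set of complexity at most $D$ has at most $D^C$ connected components, and its defining polynomials realize at most $D^C$ sign conditions.
\end{itemize}
Let $Q\subset\R^\nu$ be a cube of side at most $1$. We record three consequences.
\begin{itemize}
\item[(A3)] Let $E\subset Q$ and let $f:E\to[-R,R]$ have a graph of complexity at most $D$. Almost every point of $E$ is an interior point where $f$ is differentiable, and $\int_E|\nabla f|\le D^CR$. Indeed, on each line $f$ takes almost every value at most $D^C$ times.
\item[(A4)] If $S\subset[-D,D]^2$ has complexity at most $D$ and contains no disc of radius $\mu<1$, it is covered by $D^C/\mu$ discs of radius $\mu$. Indeed, $S$ is within distance $\mu$ of the zero set of its non-zero defining polynomials. This set has at most $D^C$ components and meets each line of a generic grid of mesh $\mu$ at most $D^C$ times.
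\item[(A5)] In a family of non-empty bounded planar sets, of complexity at most $D$, one can select a point from each set by a function whose graph has complexity at most $D^C$. Select one coordinate after the other, taking the midpoint of the leftmost component, and use (A1).
\end{itemize}

\begin{definition}{\bf (Thin sets and steep maps)}
A set $S\subset Q\times[-D,D]^2$ is {\it $(D,\mu)$-thin} if it has complexity at most $D$ and no fiber $S_s$, $s\in Q$, contains a disc of radius $\mu$. A map $y:Q\to\R^2$ is {\it $T$-steep over} $B\subset\R^2$ if $\di y(s)$ has a right inverse of norm at most $1/T\le1$ whenever $y(s)\in B$.
\end{definition}

The next two lemmas are versions of \cite[Lemma 9.9]{B2} and of the elimination in \cite{B3}. What matters in the first is that $T^{-1}$ is not multiplied by the number of maps.

\begin{lemma}\label{lem:steep}{\bf (One resonance)}
Let $S\subset Q\times B$ be $(D,\mu)$-thin. Let $\cY$ be a finite set of polynomial maps of degree at most $D$ which are $T$-steep over $B$. Then
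$$
\big|\{s\in Q\ |\ y(s)\in S_s\text{ for some }y\in\cY\}\big|\le D^C\big(T^{-1}+\#\cY\,\mu^{1/2}\big)\,.
$$
\end{lemma}

\begin{proof}
We may assume $\mu<1$. Let $F_s:=\{z\ |\ \dist(z,S_s)\geq\mu\}$. By (A4) its complement has area at most $D^C\mu$, so $\dist(\cdot,F_s)\le D^C\mu^{1/2}$. Let $E$ be the set of $s\in Q$ such that some $z\in F_s\cap[-2D,2D]^2$ satisfies
$$
\limsup_{s'\to s}\frac{\dist(z,F_{s'})}{|s'-s|}>\frac T2\,.
$$
Select such a point $z(s)$ by (A1) and (A5). For $s,s'\in E$ we have $\dist(z(s),F_{s'})\le|z(s)-z(s')|$. Hence $\|\di z\|>T/2$ almost everywhere on $E$, and (A3) gives $|E|\le D^C/T$.

Fix $y\in\cY$ and put $f(s):=\dist(y(s),F_s)$. Let $s\notin E$ be an interior point of $Q$ where $y(s)\in S_s$ and $f$ is differentiable. Let $z$ be a point of $F_s$ nearest to $y(s)$; it lies in $[-2D,2D]^2$. Choose $w$ with $|w|\le1/T$ such that $\di y(s)w$ is the unit vector pointing from $y(s)$ to $z$. As $\tau\downarrow0$,
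$$
f(s+\tau w)\le|y(s+\tau w)-z|+\dist(z,F_{s+\tau w})\le f(s)-\tau+\tau/2+o(\tau)\,.
$$
Thus $|\nabla f(s)|\geq1/2$. By (A3) these points $s$ have measure at most $D^C\mu^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:triple}{\bf (Three resonances)}
Let $S$ be $(D,\mu)$-thin. For $l=1,2$ let $\cY_l\neq\emptyset$ be a finite set of polynomial maps of degree at most $D$ which are $T_l$-steep over $[-2D,2D]^2$. The set of $s\in Q$ such that
$$
\xi\,,\ \xi+y_1(s)\,,\ \xi+y_2(s)\in S_s\qquad\text{for some }\xi\in\R^2,\ y_1\in\cY_1,\ y_2\in\cY_2
$$
has measure at most $D^C\big(T_1^{-1}+\#\cY_1\,T_2^{-1}+\#\cY_1\#\cY_2\,\mu^{1/8}\big)$.
\end{lemma}

\begin{proof}
By (A4), the set $Z_s:=\{(\xi_1-\xi,\xi_2-\xi)\ |\ \xi,\xi_1,\xi_2\in S_s\}\subset\R^4$ is covered by $D^C\mu^{-3}$ balls of radius $4\mu$. So $|Z_s|\le D^C\mu$. Let $S'_s$ be the set of $z\in\R^2$ whose section $Z_{s,z}:=\{z'\ |\ (z,z')\in Z_s\}$ contains a disc of radius $\mu^{1/4}$. By Fubini $|S_s'|\le D^C\mu^{1/2}$, so $S'$ is $(D^C,D^C\mu^{1/4})$-thin. Apply Lemma \ref{lem:steep} to $S'$ and $\cY_1$.

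For each $y_1\in\cY_1$, put $S''_s:=Z_{s,y_1(s)}$ if $y_1(s)\notin S'_s$, and $S''_s:=\emptyset$ otherwise. This set is $(D^C,\mu^{1/4})$-thin. Apply Lemma \ref{lem:steep} to $S''$ and $\cY_2$, and sum over $y_1$.
\end{proof}

\section{Matrices with exponential decay}

Let $X$ be a Banach space. For sequences $u=(u_\ell)$ in $X$ and matrices $L$ with entries in $\cL(X)$, indexed by a subset of $\Z^\nu$, we put
$$
\|u\|_\rho:=\sum_\ell e^{\rho|\ell|}\|u_\ell\|\,,\qquad \|L\|_\rho:=\sum_{m\in\Z^\nu}e^{\rho|m|}\sup_{\ell-\ell'=m}\|L(\ell,\ell')\|\,.
$$
The matrix norm is submultiplicative, and it bounds the operator norms for $\|\cdot\|_\rho$ and for $\ell^2$. The restriction of $L$ to $\Lambda\times\Lambda$ is $L_\Lambda$. The inverse of a singular matrix has norm $+\infty$.

A {\it cube of side} $n$ is a translate of $\{0,\dots,n\}^\nu$. If $\Lambda$ is a larger cube and $\ell\in\Lambda$, some cube of side $n$ inside $\Lambda$ contains all the points of $\Lambda$ within distance $n/2$ of $\ell$.

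\begin{lemma}\label{lem:paste}{\bf (Pasting)}
Let $n_0$ be large in terms of $\nu$, let $0\le\rho'\le\rho-n_0^{-1/4}$, $\rho\le2$ and $\Gamma\geq1$. Let $L$ be a matrix on a cube $\Lambda$ with $\|L\|_\rho\le e^{\sqrt{n_0}}$, and let $\cB\subset\Lambda$. Assume that for each $\ell\in\Lambda\setminus\cB$ there are $n(\ell)\geq n_0$ and a set $\Lambda(\ell)\subset\Lambda$, containing the points of $\Lambda$ within distance $n(\ell)/2$ of $\ell$, such that
$$
\|L_{\Lambda(\ell)}^{-1}\|_\rho\le\min\big(\Gamma,e^{9\sqrt{n(\ell)}}\big)\,.
$$
Put $\Gamma':=2^{\nu+2}\Gamma\,\#\Lambda$. Then:
\begin{itemize}
\item[$(i)$] if $\cB=\emptyset$, then $\|L^{-1}\|_{\rho'}\le\Gamma'$;
\item[$(ii)$] $\|u\|_{\ell^2(\Lambda\setminus\cB)}\le\Gamma'\|Lu\|_{\ell^2}+\frac14\|u\|_{\ell^2}$ for all $u$;
\item[$(iii)$] $\|L^{-1}\|_{\rho'}\le\Gamma'+2e^{2\diam\cB}\|L^{-1}\|_0$.
\end{itemize}
\end{lemma}

\begin{proof}
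Let $P$ be the projector on the sites of $\cB$. For $\ell\notin\cB$ let the $\ell$-th column of $H$ be that of $L^{-1}_{\Lambda(\ell)}$, extended by zero, and let the other columns vanish. Then $\|H\|_{\rho'}\le\Gamma'/4$ and $LH=\Id-P+R$. The entry $R(\ell',\ell)$ vanishes unless $\ell\notin\cB$ and $|\ell'-\ell|>n(\ell)/2$, and then its norm is at most $e^{10\sqrt{n(\ell)}-\rho|\ell'-\ell|}$. Therefore
$$
\|R\|_{\rho'}\le\sum_{|m|>n_0/2}e^{10\sqrt{2|m|}-n_0^{-1/4}|m|}\le\tfrac14\,.
$$
Using rows we get $H'L=\Id-P+R'$ with the same bounds. This proves $(i)$ and $(ii)$. If $G=L^{-1}$ exists, then
$$
G=(H+GP)(\Id+R)^{-1}\,,\qquad GP=(\Id+R')^{-1}(H'P+PGP)\,.
$$
Since $\|PGP\|_{\rho'}\le e^{2\diam\cB}\|G\|_0$, we obtain $(iii)$.
\end{proof}

The following is a variant of the matrix Cartan estimate of \cite{BGS}, \cite[Chapter 14]{B2}.

\begin{lemma}\label{lem:cartan}{\bf (Cartan estimate)}
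Let $\sS(x)$ be a complex $N\times N$ matrix, holomorphic for $x\in\C^2$, $|x|<10$. Let $x_*\in[0,1]^2$, $\tau\in(0,1]$ and $m,q\geq1$. Assume that $\|\sS(x)-\sS(x_*)\|\le\tau/N$ for all $x$, that $\|\sS(x_*)^{-1}\|\le e^q$, and that $\sS(x_*)$ has at most $m$ singular values smaller than $\tau$. Then, for all $H>0$,
$$
\big|\{x\in[0,1]^2\ |\ \|\sS(x)^{-1}\|\geq e^H/\tau\}\big|\le Ce^{-H/(2mq)}\,.
$$
\end{lemma}

\begin{proof}
Let $\mathsf s_1(x)\le\dots\le\mathsf s_N(x)$ be the singular values, and $f(x):=\det\sS(x)/\prod_l\max(\mathsf s_l(x_*),\tau)$. Since $\max(\mathsf s_l(x),\tau)\le(1+1/N)\max(\mathsf s_l(x_*),\tau)$, we have
$$
|f(x)|\le e\min(1,\mathsf s_1(x)/\tau)\,,\qquad |f(x_*)|\geq e^{-mq}\,.
$$
So the set to be estimated lies in $\{|f|\le e^{1-H}\}$.

We use Cartan's theorem \cite[Chapter I, Theorem 11]{Le}. If $h$ is holomorphic on $|z|\le2eR$ with $h(0)=1$ and $|h|\le e^P$, and $\mu\in(0,1]$, then $\log|h|\geq-P(2+\log\frac{3e}{2\mu})$ on $|z|\le R$, outside discs whose radii add up to at most $4\mu R$. Apply it to $f/f(x_*)$ on each real line through $x_*$, with $R=\sqrt2$ and $P=2mq$, and integrate over the directions.
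\end{proof}

\part{Construction of $3d$ Stokes waves}\label{part:II}

From now on $C$ and $\gamma$ denote large and small positive constants. They may depend on $\nu$, on the physical parameters and on a given family of waves, but never on the scale $j$.

\section{The equations in Fourier space}\label{sec:eq}

{\bf Flattening.} Let $h_0:=\min(\tth,1)$. Fix a smooth function $\chi(z)$ equal to $1$ near $0$ and to $0$ for $z\le-h_0/2$. Put $\phi(x,z):=\Phi(x,z+\chi(z)\eta(x))$ and $V=(V_h,V_3):=\nabla_{x,z}\phi$. For small $\eta$, system \eqref{WW} is equivalent to the bottom condition together with
\begin{gather}
{\rm div}(V+f)=0\,,\qquad (V+f)_3|_{z=0}=-c\cdot\nabla\eta\,,\label{flat1}\\
(g-\kappa\Delta)\eta-c\cdot V_h|_{z=0}+q=0\,.\label{flat2}
\end{gather}
Here, with $V$ evaluated at $z=0$ in $q$,
\begin{align*}
f_h&:=\chi'\eta V_h-\chi V_3\nabla\eta\,,\qquad
f_3:=-\chi\nabla\eta\cdot V_h+\frac{\chi^2|\nabla\eta|^2-\chi'\eta}{1+\chi'\eta}V_3\,,\\
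q&:=V_3\,c\cdot\nabla\eta+\tfrac12|V_h-V_3\nabla\eta|^2+\tfrac12V_3^2-\kappa\,{\rm div}\Big(\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\nabla\eta\Big)\,.
\end{align*}
Let $\mathcal C:=C([-h_0,0],\C^3)$. Let $X:=\C\times\mathcal C$, with norm $(|v|^2+\|W\|^2)^{1/2}$, and $Y:=\C\times\C^2\times\C^{2\times2}\times\mathcal C$. At each point $x$ we have $(q,f)=\cQ(\eta,\nabla\eta,\nabla^2\eta,V)$, where $\cQ:Y\to X$ is holomorphic near $0$ and $\cQ(0)=0$, $\di\cQ(0)=0$.
\\[1mm]
{\bf The multipliers.} Let $\xi\neq0$ and $r=|\xi|$. The Neumann Green function of $-\partial_z^2+r^2$ on $(-\tth,0)$ is
$$
G(z,z')=\frac{\cosh(rz_>)\cosh(r(z_<+\tth))}{r\sinh(r\tth)}\,,\qquad z_>:=\max(z,z')\,,\quad z_<:=\min(z,z')\,,
$$
and $G=r^{-1}\cosh(rz_>)e^{rz_<}$ if $\tth=\infty$. For the coefficients of $e^{\im\xi\cdot x}$, equation \eqref{flat1} reads
\begin{equation}\label{phi}
\phi(z)=-\im(c\cdot\xi)G(z,0)\,\eta+\int_{-h_0}^0\big(\im\xi\cdot f_h(z')\,G-f_3(z')\,\partial_{z'}G\big)\di z'\,.
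\end{equation}
We write the restriction of $(\im\xi\phi,\phi')$ to $[-h_0,0]$ as $\mathsf E(\xi)\eta+\mathsf R(\xi)f$. For the zero mode, \eqref{flat1} is solved by $\mathsf E(0):=0$ and $\mathsf R(0)f:=(0,0,-f_3)$.

Our unknown is $u=(v,W)\in X$, where $v:=(g+\kappa|\xi|^2)\eta$ and $W:=V-\mathsf E(\xi)\eta$. Define
\begin{align*}
A(\xi)u&:=\big(\eta,\ \im\xi\eta,\ -\xi\otimes\xi\,\eta,\ \mathsf E(\xi)\eta+W\big)\,,\\
B(\xi)(q,f)&:=\big(q-c\cdot(\mathsf R(\xi)f)_h(0),\ -\mathsf R(\xi)f\big)\,,\\
\mathsf D(\xi)u&:=(d(\xi)v,W)\,,\qquad d(\xi):=1-\frac{(c\cdot\xi)^2}{\omega(|\xi|)^2}\,,\quad d(0):=1\,.
\end{align*}
Note that $c\cdot(\mathsf E(\xi)\eta)_h(0)=(1-d(\xi))v$. For $u=\sum_\ell u_\ell e^{\im K\ell\cdot x}$, equations \eqref{flat1}--\eqref{flat2} therefore become
\begin{equation}\label{F}
F(K,u):=\mathsf D_Ku+B_K\cQ(A_Ku)=0\,,
\end{equation}
where $(A_Ku)_\ell:=A(K\ell)u_\ell$, and similarly for $B_K,\mathsf D_K$. The map $\cQ$ acts on sequences through its Taylor series and convolution. It is holomorphic on a ball for $\|\cdot\|_\rho$, with radius and bounds independent of $\rho\geq0$ and of $\nu$.

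\begin{lemma}\label{lem:mult}{\bf (Properties of the multipliers)}
\begin{itemize}
\item[$(i)$] In polar coordinates $(r,\theta)$, $r>0$, the functions $A,B,d$ extend holomorphically and boundedly to a complex neighborhood of $[0,\infty)\times\R$ of fixed width.
\item[$(ii)$] They extend holomorphically, with a uniform bound, to the union of the complex balls of center $\xi\in\R^2\setminus\{0\}$ and radius $\gamma\min(1,|\xi|)$.
\item[$(iii)$] $d\to1$ at infinity, and $|\{|d|\le\tau\}|\le C\sqrt\tau$ for $\tau\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{phi}, $\mathsf R(\xi)$ is $\mathsf R(0)$ plus an integral operator. Its kernels are $r^2G$, $r\partial_zG$, $r\partial_{z'}G$ and $\partial_z\partial_{z'}G$, taken off the diagonal and multiplied by trigonometric polynomials in $\theta$. They are holomorphic in $r$ near $[0,\infty)$, including $r=0$, and bounded by $C(1+|r|)e^{-{\rm Re}\,r\,|z-z'|}$. Hence $\|\mathsf R\|\le C$, and likewise $\|\mathsf E\|\le C(1+|r|)$. Together with
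$$
d=1-\frac{|c|^2\,r\cos^2\theta}{(g+\kappa r^2)\tanh(\tth r)}
$$
this proves $(i)$, which implies $(ii)$. Finally, the condition $|d|\le\tau$ bounds $r$, and for each $r$ it confines $\cos^2\theta$ to an interval of length $4\tau$.
\end{proof}

\noindent
{\bf Symmetries.} The map $F(K,\cdot)$ commutes with the translations $u_\ell\mapsto e^{\im\ell\cdot\vartheta}u_\ell$ and with the reversal $(v,W_h,W_3)_\ell\mapsto(v,W_h,-W_3)_{-\ell}$. For real $K$ it also commutes with $u_\ell\mapsto\overline{u_{-\ell}}$. The fixed points of the last two maps are called {\it reversible} and {\it real}. If $u$ is both, then $v_\ell=v_{-\ell}\in\R$.
\\[1mm]
{\bf The linearized operator.} For a sequence $b$ in $\cL(Y,X)$ and $\xi\in\R^2$, let $L(\xi)=L(K,b;\xi)$ be the matrix with entries
$$
\mathsf D(\xi+K\ell)\delta_{\ell\ell'}+T(\ell,\ell')\,,\qquad T(\ell,\ell'):=B(\xi+K\ell)\,b_{\ell-\ell'}\,A(\xi+K\ell')\,.
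$$
For $b=\di\cQ(A_Ku)$ we have $\di_uF=L(0)$. Moreover $L_{\ell+\Lambda}(\xi)$ is a translate of $L_\Lambda(\xi+K\ell)$.

We fix a small $\gamma_0>0$, independent of $\nu$, such that for $\|u\|_\rho\le2\gamma_0$ the flattening and $\cQ(A_Ku)$ are well defined and $\sup\|A\|\sup\|B\|\,\|b\|_\rho\le1/8$. We call $b$ {\it $\rho$-small} when the last inequality holds. Splitting $X=\C\times\mathcal C$, we can then form the Schur complement
$$
\sS_\Lambda(\xi):={\rm diag}\big(d(\xi+K\ell)\big)+T_{00}-T_{01}(\Id+T_{11})^{-1}T_{10}\,,
$$
where all the blocks are restricted to $\Lambda$. It is a matrix with scalar entries, and
\begin{equation}\label{schur}
\|\sS_\Lambda^{-1}\|_\rho\le\|L_\Lambda^{-1}\|_\rho\le2+2\|\sS_\Lambda^{-1}\|_\rho\,.
\end{equation}

\begin{lemma}\label{lem:wave}{\bf (From sequences to waves)}
Let $\nu\le\infty$ and let $K$ be real, with $K\ell\neq0$ for $\ell\neq0$. If $u$ is a real solution of \eqref{F} with $\|u\|_0\le\gamma_0$, then $\eta:=\sum_\ell(g+\kappa|K\ell|^2)^{-1}v_\ell\,e^{\im K\ell\cdot x}$ is the surface of a Stokes wave with speed $c$.
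\end{lemma}

\begin{proof}
Clearly $\eta\in C^2$. Put $(q,f):=\cQ(A_Ku)$. Define $\phi_\ell$ on $(-\tth,0]$ by \eqref{phi} with $\xi=K\ell$ if $\ell\neq0$, and by $\phi_0'=-(f_0)_3$. By the kernel bounds above, the gradients of $\phi_\ell(z)e^{\im K\ell\cdot x}$ are summable in the uniform norm. Hence $\phi:=\sum_\ell(\phi_\ell(z)e^{\im K\ell\cdot x}-\phi_\ell(0))$ is $C^1$, has bounded gradient and satisfies the bottom condition.

The second component of \eqref{F} says that $\nabla_{x,z}\phi$ is, on $[-h_0,0]$, the last component of $A_Ku$. So \eqref{flat1} holds weakly. The first component of \eqref{F} is \eqref{flat2}. Thus $\Phi$ is harmonic, is $C^1$ up to the boundary, and solves \eqref{WW}.
\end{proof}

\section{Singular sets}

Let $\beta:=1/(20\nu)$. We use the scales
$$
M_j:=2^j\,,\quad\Lambda_j:=\{|\ell|\le M_j\}\,,\quad\rho_j:=1+\tfrac1j\,,\quad n_j:=\lceil M_j^{\beta^3}\rceil\,,\quad N_j:=\lceil M_j^\beta\rceil\,.
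$$
All statements are for large $j$, and $K$ stays in a bounded set.

\begin{definition}{\bf (Regular points)}
Let $K$ be real and $\theta\in\{1,\dots,9\}$. A point $\xi\in\R^2$ is {\it $(j,\theta)$-regular} for $(K,b)$ if, for at least one $n\in\{n_j,N_j\}$,
$$
|\xi+K\ell|\geq e^{-\theta\sqrt n}\quad\forall|\ell|\le n\,,\qquad
\|L_\Lambda(\xi)^{-1}\|_{\rho_{j+1}}\le e^{\theta\sqrt n}\quad\text{for all cubes $\Lambda\ni0$ of side }n\,.
$$
The other points form the {\it singular set} $\Sigma_j^\theta(K,b)$.
\end{definition}

If $b$ is $\rho_j$-small, then $\Sigma_j^\theta\subset\{|\xi|\le CN_j\}$, by Lemma \ref{lem:mult}-$(iii)$ and a Neumann series.

\begin{lemma}\label{lem:stab}{\bf (Stability)}
Let $b$ be $0$-small and $\theta\le8$. Assume $|\xi-\xi'|+|K-K'|+\|b-b'\|_0\le e^{-4N_j}$. If $\xi$ is $(j,\theta)$-regular for $(K,b)$, then $\xi'$ is $(j,\theta+1)$-regular for $(K',b')$.
\end{lemma}

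\begin{proof}
By Lemma \ref{lem:mult}-$(ii)$, the multipliers are $Ce^{\theta\sqrt n}$-Lipschitz near the points $\xi+K\ell$. On a cube of side $n$ the two matrices thus differ by at most $Cn\,e^{2n+\theta\sqrt n-4N_j}\le e^{-n}$ in $\|\cdot\|_{\rho_{j+1}}$. A Neumann series concludes the proof.
\end{proof}

\begin{lemma}\label{lem:approx}{\bf (Semi-algebraic approximation)}
Let $Q\subset\R^\nu$ be a cube of side $r\in[e^{-M_j},1]$. Let $K(s)$ and $b(s)$ be holomorphic on the concentric polydisc of radius $r$, with $K$ real on $Q$ and $b(s)$ $\rho_j$-small. There are a real polynomial $\tilde K$ of degree at most $CM_j$ and a set $S\subset Q\times\R^2$ of complexity at most $M_j^C$ such that
$$
\|\tilde K-K\|_{C^1(Q)}\le e^{-M_j}\,,\qquad\Sigma_j^3(K(s),b(s))\subset S_s\subset\Sigma_j^1(K(s),b(s))\quad\forall s\in Q\,.
$$
\end{lemma}

\begin{proof}
We make three replacements in $\sS_\Lambda$, each with error at most $e^{-M_j}$. First, replace $K$ and $b$ by Taylor polynomials $\tilde K,\tilde b$ of degree $CM_j$. Second, by Lemma \ref{lem:mult}-$(ii)$, the annulus $e^{-N_j}\le|\zeta|\le CN_j$ is covered by $CN_j^2$ disjoint squares, on each of which we can replace $A,B,d$ by Taylor polynomials of degree $CM_j$. Third, truncate the Neumann series of $(\Id+T_{11})^{-1}$ after $CM_j$ terms.

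This gives a matrix $\tilde\sS_\Lambda(s,\xi)$ whenever all the $\xi+\tilde K\ell$, $\ell\in\Lambda$, lie in the annulus. For cubes $\Lambda\ni0$ of side at most $N_j$ we have $\|\tilde\sS_\Lambda-\sS_\Lambda\|_{\rho_{j+1}}\le e^{-N_j}$.

Let $S$ be the set of $(s,\xi)$ with $|\xi|\le CN_j$ for which neither $n\in\{n_j,N_j\}$ satisfies the following: $|\xi+\tilde K\ell|\geq e^{-2\sqrt n}$ for $|\ell|\le n$, and
$$
|\tilde\sS_\Lambda^{-1}(\ell,\ell')|\le e^{2\sqrt n-\rho_{j+1}|\ell-\ell'|}\qquad\text{for all cubes $\Lambda\ni0$ of side $n$ and all }\ell,\ell'\in\Lambda\,.
$$
The inclusions follow from \eqref{schur} and a Neumann series.

The squares containing the points $\xi+\tilde K\ell$ are determined by the signs of $M_j^C$ polynomials. By (A2) there are at most $M_j^C$ cases. In each case the entries of $\tilde\sS_\Lambda$ are polynomials in $(s,\xi)$ of degree at most $M_j^C$. Cramer's rule gives the bound on the complexity.
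\end{proof}

\section{The Lyapunov-Schmidt reduction and regular families}

For $s$ near a compact subset of $I^\nu$ and small $\lambda\in\C^\nu$, let $K(s,\lambda)$ consist of the vectors $k_i$ obtained by rotating $\kk(s_i)$ by the angle $\lambda_i$. A sequence $u$ {\it has amplitudes} $a\in\C^\nu$ if
$$
v_{e_i}=v_{-e_i}=\bar v_i:=\tfrac12(g+\kappa s_i^2)\,a_i\,,\qquad i=1,\dots,\nu\,.
$$
Let $\Pi_j$ be the projector on the sequences supported in $\Lambda_j$ with $v_{\pm e_i}=0$ for all $i$. The truncated {\it range equation} is
\begin{equation}\label{range}
\Pi_jF(K,u)=0\,,\qquad{\rm supp}\,u\subset\Lambda_j\,.
\end{equation}
Its linearization is represented by the matrix $\cL_j(K,u)$, obtained from $L_{\Lambda_j}(0)$ by replacing the rows and columns of the coordinates $v_{\pm e_i}$ by those of the identity.

Given $p\geq3$, put $r_j:=e^{-3j^p}$. A real pair $(K,u)$ with ${\rm supp}\,u\subset\Lambda_j$ and $\|u\|_{\rho_j}\le\gamma_0$ is {\it $j$-nonresonant} if
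\begin{equation}\label{nonres}
|c\cdot K\ell|\geq M_j^{-\nu-1}\quad\forall\ell\in\Lambda_j\setminus\{0\}\,,\qquad\|\cL_j(K,u)^{-1}\|_{\rho_j}\le e^{j^p}\,.
\end{equation}
Equation \eqref{range} involves the multipliers only at the points $K\ell$, $\ell\in\Lambda_j$. So the first inequality and Lemma \ref{lem:mult}-$(ii)$ imply that
\begin{equation}\label{lip}
\Pi_jF,\ \cL_j,\ b\ \text{ are holomorphic and $M_j^C$-Lipschitz within distance $M_j^{-\nu-3}$ of }(K,u)\,,
\end{equation}
for the norms $\|\cdot\|_{\rho_j}$.

\begin{lemma}\label{lem:range}{\bf (Range equation)}
Let $u_*$ be reversible, supported in $\Lambda_j$, with amplitudes $a_*$. Assume that $(K(s,\lambda_*),u_*)$ is within distance $M_jr_j$ of a $j$-nonresonant pair, and that $\|\Pi_jF\|_{\rho_j}\le r_j$ at this point.

For $(\lambda,a)$ in the polydisc of center $(\lambda_*,a_*)$ and radius $r_j$, equation \eqref{range} with $K=K(s,\lambda)$ has a unique solution $\uu_j(\lambda,a)$ with amplitudes $a$ in the ball $\|u-u_*\|_{\rho_j}\le r_j^{1/2}$. It is reversible, holomorphic and $M_j^Ce^{j^p}$-Lipschitz. Every $u$ in this ball, supported in $\Lambda_j$ and with amplitudes $a$, satisfies
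\begin{equation}\label{apost}
\|u-\uu_j(\lambda,a)\|_{\rho_j}\le4e^{j^p}\|\Pi_jF(K,u)\|_{\rho_j}\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lip}, the inverse $G$ of $\cL_j(K(s,\lambda_*),u_*)$ has norm at most $2e^{j^p}$. On sequences with amplitudes $a$, the map $u\mapsto u-G\,\Pi_jF(K,u)$ has Lipschitz constant at most $M_j^Ce^{j^p}r_j^{1/2}\le1/2$ in the ball. It moves the point nearest to $u_*$ by at most $M_j^Ce^{j^p}r_j\ll r_j^{1/2}$. The contraction principle gives all the claims.
\end{proof}

Suppose in addition that
\begin{equation}\label{div}
a_i=0\quad\Longrightarrow\quad{\rm supp}\,\uu_j(\lambda,a)\subset\{\ell_i=0\}\,.
\end{equation}
Then the scalar component of $F(K,\uu_j)_{e_i}$ vanishes for $a_i=0$. Dividing it by $\bar v_i$ we get a holomorphic function $\cE_{j,i}(\lambda,a)$. The {\it bifurcation equation} is $\cE_j:=(\cE_{j,i})_{i\le\nu}=0$. It makes sense also when some amplitudes vanish. On the polydisc of half the radius the division costs at most a factor $C/r_j$. This is clear where $|a_i|\geq r_j/8$, and elsewhere it follows from the maximum principle.

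\begin{definition}\label{def:family}{\bf (Regular family)}
Let $\cG\subset I^\nu$ be compact and $a\in\R^\nu$. A {\it regular family} over $\cG$ with amplitudes $a$ consists of constants $p\geq3$, $\sigma>0$ and, for all large $j$, holomorphic maps $\lambda_j(s),u_j(s)$ on the complex $r_j$-neighborhood $\cO_j$ of $\cG$, real for real $s$. The sequence $u_j$ is reversible, has amplitudes $a$, is supported in $\Lambda_j$, and is supported in $\{\ell_i=0\}$ whenever $a_i=0$. With $K_j:=K(s,\lambda_j)$ and $b_j:=\di\cQ(A_{K_j}u_j)$ we require:
\begin{itemize}
\item[(R1)] on $\cO_j$, $\ |\lambda_j-\lambda_{j-1}|+\|u_j-u_{j-1}\|_{\rho_j}\le e^{-\sqrt{M_j}}$; also $\sup_j\sup_{\cO_j}(|\lambda_j|+\|u_j\|_{\rho_j})<\gamma_0$;
\item[(R2)] on $\cG$, the pair $(K_j,u_j)$ is $j$-nonresonant;
\item[(R3)] on $\cO_j$, the pair $(K_j,u_j)$ solves \eqref{range}, $\cE_j(\lambda_j,a)=0$, and $\partial_\lambda\cE_j(\lambda_j,a)^{-1}$ is bounded uniformly in $s$ and $j$;
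\item[(R4)] on $\cG$, $\ |\Sigma_j^1(K_j,b_j)|\le\exp(-M_j^\sigma)$;
\item[(R5)] on $\cG$, let $(K,\dot K):=\lim_j(K_j,\di_sK_j)$. For every $\ell\in\R^\nu\setminus\{0\}$ we have $c\cdot\dot K\ell\neq0$, and if $K\ell=0$ then $\dot K\ell:\R^\nu\to\R^2$ is onto.
\end{itemize}
\end{definition}

Let us check that (R3) and (R5) make sense. By (R1) and Cauchy's estimates, the derivatives of order at most two of $\lambda_j,u_j$ are bounded, uniformly in $j$, on the $r_j/2$-neighborhood of $\cG$. For the same reason $(K_j,\di_sK_j)$ converges on $\cG$ in the Lipschitz norm, with increments at most $Cr_j^{-2}e^{-\sqrt{M_j}}$. Lemma \ref{lem:range} applies at $(\lambda_j(s),u_j(s))$ for all $s\in\cO_j$. As soon as $r_j$ is smaller than all the non-zero $|a_i|$, property \eqref{div} follows from uniqueness and translation invariance.

By (R1), (R2) and \eqref{lip}, for $s\in\cG$ and $j>i$,
\begin{equation}\label{close}
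|K_j-K_i|+\|b_j-b_i\|_0\le e^{-\sqrt{M_i}}\,.
\end{equation}
The {\it limit} $(K,u):=\lim_j(K_j,u_j)$ exists in $\|\cdot\|_1$ and is real and reversible. It satisfies
\begin{equation}\label{limit}
|c\cdot K\ell|\geq C^{-1}|\ell|^{-\nu-1}\quad\forall\ell\neq0\,,\qquad F(K,u)=0\,.
\end{equation}
Indeed $F(K_j,u_j)$ vanishes on $\Lambda_j$, by (R3) and reversibility. We can pass to the limit in each coefficient because the multipliers are bounded, and continuous off the origin.

We may always decrease $\sigma$ and increase $p$. We therefore assume that $\sigma\le\beta^3/4$ and that the indices
$$
j':=\min\{i\ |\ M_i^\sigma\geq j^3\}\,,\qquad j'':=\min\{i\ |\ M_i^\sigma\geq N_{j'}^2\}
$$
satisfy
\begin{equation}\label{scales}
j'<j''\,,\qquad M_{j''}\le j^{p-1}\,,\qquad n_{j'}\geq j^{12}\,,\qquad r_{j'}^{-1}=M_j^{o(1)}\,.
\end{equation}

\begin{lemma}\label{lem:trans}{\bf (Transversality)}
Assume only {\rm(R1)} and {\rm(R5)}. There is $\gamma>0$ such that the following holds for $\ell\in\Z^\nu\setminus\{0\}$.
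\begin{itemize}
\item[$(i)$] Suppose that on a cube all values of $(\tilde K,\di_s\tilde K)$ are $\gamma$-close to values of $(K,\dot K)$. Then $s\mapsto\tilde K(s)\ell$ is $\gamma|\ell|$-steep over $\{|\xi|\le\gamma|\ell|\}$, provided $\gamma|\ell|\geq1$.
\item[$(ii)$] If $\tilde K-K$ is $\gamma$-Lipschitz on a measurable set $E\subset\cG$, then $|\{s\in E\ |\ |c\cdot\tilde K(s)\ell|\le\tau\}|\le C\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Item $(i)$ follows from (R5) and the compactness of $\cG\times S^{\nu-1}$. For $(ii)$, fix a large $i$ and cover $\cG$ by finitely many cubes on which $\di_sK_i$ is nearly constant. On each cube one partial derivative of $c\cdot K_i\ell$ has modulus at least $|\ell|/C$. This dominates the Lipschitz constant of $c\cdot(\tilde K-K_i)\ell$. We conclude by Fubini.
\end{proof}

\section{Continuation in the amplitudes}\label{sec:cont}

\begin{proposition}\label{prop:main}{\bf (Continuation)}
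Consider a regular family over $\cG^\circ$ with amplitudes $a^\circ$ and limits $K^\circ,\dot K^\circ,u^\circ$, and let $\delta>0$. There is $\varepsilon>0$ such that, for every $a\in\R^\nu$ with $|a-a^\circ|\le\varepsilon$, there is a regular family with amplitudes $a$ over a set $\cG\subset\cG^\circ$, with
$$
|\cG^\circ\setminus\cG|<\delta\,,\qquad\|(K,\dot K)-(K^\circ,\dot K^\circ)\|_{{\rm Lip}(\cG)}+\sup_\cG\|u-u^\circ\|_1<\delta\,.
$$
\end{proposition}

\begin{proof}
Fix $j_0$ large and put $\varepsilon:=e^{-M_{j_0}}$. For $j\le j_0$ we keep the given family and set $\cG_j:=\cG^\circ$. For $j>j_0$ we construct inductively a measurable set $\cG_j\subset\cG_{j-1}$ and maps $\lambda_j,u_j$ with amplitudes $a$. They will satisfy \eqref{div} and (R1)--(R4) with $\cG_j$ in place of $\cG$.

The consequences of (R1) noted above hold for the maps already constructed, with constants independent of $j_0$. In particular these maps are as close to the given limits as we wish. Throughout the step we write $i:=j'$.
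\\[1mm]
{\sc Step 1 (Choice of $\cG_j$).} {\it There is $\cG_j$ with $|\cG_{j-1}\setminus\cG_j|\le M_j^{-\beta^4/2}$ such that, for $s\in\cG_j$,}
\begin{equation}\label{E0}
|c\cdot K_{j-1}\ell|\geq2M_j^{-\nu-1}\qquad\forall\ell\in\Lambda_j\setminus\{0\}\,.
\end{equation}
{\it Moreover, if $K$ is real and $|K-K_i(s)|+\|b-b_i(s)\|_0\le e^{-\sqrt{M_i}}$, the set $\Sigma:=\Sigma_i^4(K,b)$ satisfies}
\begin{align}
&K\ell\notin\Sigma&&\text{if}\quad M_j/4<|\ell|\le M_j\,,\label{E1}\\
&\{\xi,\xi+K\ell_1,\xi+K\ell_2\}\not\subset\Sigma&&\text{if}\quad\xi\in\R^2,\ \ n_j^\beta<|\ell_1|\le2n_j,\ \ \tfrac12N_j^\beta<|\ell_2|\le2N_j\,.\label{E2}
\end{align}

By Lemma \ref{lem:trans}-$(ii)$, condition \eqref{E0} removes a set of measure at most $C/M_j$. Cover $\cG_{j-1}$ by $Cr_i^{-\nu}$ cubes $Q$ of side $r_i/(10\nu)$ which meet it. On each $Q$ apply Lemma \ref{lem:approx} at the scale $i$ to $K_i,b_i$, obtaining $\tilde K$ and $S$. For $s\in\cG_{j-1}\cap Q$ we have $|S_s|\le e^{-j^3}$, by (R4). So these fibers are unchanged if we empty all the fibers that contain a disc of radius $e^{-j^2}$. After this, $S$ is $(j^C,e^{-j^2})$-thin.

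For $|\ell|\le M_j$ we have $|K\ell-\tilde K(s)\ell|\le CM_je^{-\sqrt{M_i}}\ll e^{-4N_i}$. By Lemma \ref{lem:stab}, if \eqref{E1} or \eqref{E2} fails, it also fails with $\tilde K(s)$ in place of $K$ and $S_s\supset\Sigma^3_i(K_i,b_i)$ in place of $\Sigma$.

All the vectors $\ell$ involved have $|\ell|\geq M_j^{\beta^4}\gg j^C$. Lemma \ref{lem:trans}-$(i)$ thus gives the steepness of the maps $\tilde K\ell$ required in Lemmata \ref{lem:steep} and \ref{lem:triple}. The measure to be removed is at most
$$
r_i^{-\nu}j^C\big(M_j^{-1}+n_j^{-\beta}+n_j^\nu N_j^{-\beta}+M_j^{2\nu}e^{-j^2/8}\big)\le M_j^{-\beta^4+o(1)}\,,
$$
by \eqref{scales} and because $\beta^2-\nu\beta^3\geq\beta^4$.
\\[1mm]
{\sc Step 2 (The linearized operator).} {\it For $s\in\cG_j$,}
\begin{equation}\label{inv}
\|\cL_j(K_{j-1},u_{j-1})^{-1}\|_{\rho_j}\le\tfrac12e^{j^p}\,.
\end{equation}

We apply Lemma \ref{lem:paste}-$(i)$ on $\Lambda_j$, with $\rho=\rho_{j-1}$, $\rho'=\rho_j$, $n_0=n_i\geq j^{12}$ and $\Gamma=e^{(j-1)^p}$. If $|\ell|\le M_j/4$, take $\Lambda(\ell)=\Lambda_{j-1}$ and $n(\ell)=M_j/2$, and use (R2) at the scale $j-1$.

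If $|\ell|>M_j/4$, then $K_{j-1}\ell$ is $(i,4)$-regular for $(K_{j-1},b_{j-1})$, by \eqref{close} and \eqref{E1}. This provides a cube $\Lambda(\ell)$ of side $n_i$ or $N_i$. It does not contain the sites $\pm e_1,\dots,\pm e_\nu$, so on it $\cL_j$ coincides with $L(0)$. The lemma gives the bound $M_j^Ce^{(j-1)^p}$, which implies \eqref{inv} since $p\geq3$.
\\[1mm]
{\sc Step 3 (Range and bifurcation equations).} Let $s\in\cO_j$. Denote by $a_*$ the amplitudes of $u_{j-1}$, so that $a_*=a^\circ$ if $j=j_0+1$ and $a_*=a$ otherwise. Let $(\lambda,a')$ lie in the polydisc of center $(\lambda_{j-1},a_*)$ and radius $r_j$.

The sequence $\Pi_jF(K,\uu_{j-1}(\lambda,a'))$ is supported in $\{|\ell|>M_j/2\}$, and it is bounded for $\|\cdot\|_{\rho_{j-1}}$. Its norm $\|\cdot\|_{\rho_j}$ is therefore at most $Ce^{-M_j/(2j^2)}$. By \eqref{E0} and \eqref{inv}, Lemma \ref{lem:range} applies at $(\lambda_{j-1},u_{j-1})$ and defines $\uu_j$. By its Lipschitz bound, $\uu_{j-1}(\lambda,a')$ lies within $\frac12r_j^{1/2}$ of $u_{j-1}$. So \eqref{apost} gives
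\begin{equation}\label{incr}
\|\uu_j-\uu_{j-1}\|_{\rho_j}\le e^{-2\sqrt{M_j}}\,.
\end{equation}

If $a'_l=0$, then $\uu_{j-1}(\lambda,a')$ is invariant under the translations in the $l$-th angle. By \eqref{incr}, the translates of $\uu_j(\lambda,a')$ stay in the ball of uniqueness. Hence $\uu_j(\lambda,a')$ is invariant too, which is \eqref{div}. On the polydisc of half the radius we then have
\begin{equation}\label{incrE}
|\cE_j|\le Cr_j^{-1}\,,\qquad|\cE_j-\cE_{j-1}|\le Cr_j^{-1}e^{-2\sqrt{M_j}}\,.
\end{equation}

We have $|a-a_*|\le e^{-2\sqrt{M_j}}$. By (R3) at the scale $j-1$, \eqref{incrE} and Cauchy's estimates, the contraction principle gives a locally unique solution $\lambda_j$ of $\cE_j(\lambda_j,a)=0$. Put $u_j:=\uu_j(\lambda_j,a)$. The quantities $\lambda_j$, $u_j$ and $\partial_\lambda\cE_j(\lambda_j,a)$ differ from their predecessors by at most $r_j^{-C}e^{-2\sqrt{M_j}}$.

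This proves (R1) and (R3), for $j_0$ large. Property (R2) follows from \eqref{E0}, \eqref{inv} and \eqref{lip}. By local uniqueness the new maps are holomorphic in $s$, and real for real $s$.
\\[1mm]
{\sc Step 4 (Area of the singular set).} We prove (R4). Fix $s\in\cG_j$; regularity now refers to $(K,b):=(K_j,b_j)$. Lemma \ref{lem:paste} will be used with $\rho=\rho_j$ and $\rho'=\rho_{j+1}$.

{\it Cells.} Put $\varrho:=e^{-5N_i}$. By (R2), the points of $Z:=\{-K\ell\ |\ |\ell|\le N_j\}$ are $M_j^{-\nu-2}$-separated. We cover the disc $\{|\xi|\le CN_j\}$ by at most $\varrho^{-5}$ cells $\Psi([0,1]^2)$ of the two types
\begin{align*}
\Psi(x)&=\xi_0+\varrho^2x\,,&&\dist(\xi_0,Z)\geq\varrho/2\,,\\
\Psi(x)&=\xi_0+\varrho x_1\big(\cos(\theta_0+\varrho x_2),\sin(\theta_0+\varrho x_2)\big)\,,&&\xi_0\in Z\,.
\end{align*}
Each cell has area at least $\varrho^4$ and diameter at most $2\varrho$, and $\Psi$ does not increase areas.

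For $\Lambda\subset\{|\ell|\le N_j\}$, the matrix $\sS_\Lambda\circ\Psi$ extends holomorphically to $|x|<10$, with oscillation at most $M_j^C\varrho$. This follows from Lemma \ref{lem:mult}-$(i)$ at the site, if any, where $\xi_0+K\ell=0$, and from Lemma \ref{lem:mult}-$(ii)$ at the other sites.

{\it A good point.} Fix a cell. By (R4) at the scale $j''$, \eqref{close} and Lemma \ref{lem:stab}, we have $|\Sigma^2_{j''}(K,b)|\le e^{-N_i^2}$. Since $(3N_j)^\nu e^{-N_i^2}<\varrho^4$, the cell contains a point $\xi_*$ such that $\xi_*+K\ell$ is $(j'',2)$-regular for all $|\ell|\le N_j$. By Lemma \ref{lem:paste}-$(i)$, \eqref{schur} and \eqref{scales},
\begin{equation}\label{good}
\|\sS_\Lambda(\xi_*)^{-1}\|\le e^{j^p}\qquad\text{for all cubes $\Lambda\ni0$ of side $n_j$ or }N_j\,.
\end{equation}

{\it A single cluster.} Let $\cB_n:=\{|\ell|\le n\ |\ \xi_*+K\ell\in\Sigma_i^4(K,b)\}$. We claim that
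\begin{equation}\label{cluster}
\diam\cB_n\le n^\beta\qquad\text{for some }n\in\{n_j,N_j\}\,.
\end{equation}
If this fails for $n_j$, there are $\ell_0,\ell_0+\ell_1\in\cB_{n_j}$ with $n_j^\beta<|\ell_1|\le2n_j$. By \eqref{E2} with $\xi=\xi_*+K\ell_0$, all of $\cB_{N_j}$ is then within distance $\frac12N_j^\beta$ of $\ell_0$. This proves \eqref{cluster}. Fix this $n$ and a cube $\Lambda\ni0$ of side $n$, and put $\cB:=\cB_n\cap\Lambda$. Then $\#\cB\le m:=2^\nu n^{1/20}$.

{\it Few small singular values.} Let $v\in\C^\Lambda$ vanish on $\cB$, and put $u:=(v,-(\Id+T_{11})^{-1}T_{10}v)$. Then $L_\Lambda(\xi_*)u=(\sS_\Lambda(\xi_*)v,0)$ and $\|u\|_{\ell^2}\le2\|v\|_{\ell^2}$. Lemma \ref{lem:paste}-$(ii)$, with $\Gamma=e^{4\sqrt{N_i}}$, gives
$$
\|\sS_\Lambda(\xi_*)v\|_{\ell^2}\geq\tau\|v\|_{\ell^2}\,,\qquad\tau:=e^{-N_i}\,.
$$
Hence $\sS_\Lambda(\xi_*)$ has at most $m$ singular values smaller than $\tau$.

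{\it Conclusion.} Since $M_j^C\varrho\le\tau/\#\Lambda$ and \eqref{good} holds, we can apply Lemma \ref{lem:cartan} with $q=j^p$ and $H=n^{2/5}$. Note that $2mq\le n^{1/10}$. Outside a subset of the cell of area $C\exp(-n^{3/10})$ we get, by \eqref{schur},
$$
\|L_\Lambda(\xi)^{-1}\|_0\le M_j^Ce^{n^{2/5}+N_i}\,.
$$
By Lemma \ref{lem:stab}, the point $\xi+K\ell$ is $(i,5)$-regular for every $\xi$ in the cell and every $\ell\in\Lambda\setminus\cB$. So Lemma \ref{lem:paste}-$(iii)$ and \eqref{cluster} yield
$$
\|L_\Lambda(\xi)^{-1}\|_{\rho_{j+1}}\le M_j^Ce^{2n^\beta+n^{2/5}+N_i}\le e^{\sqrt n}\,.
$$
We sum the exceptional areas over all cubes and cells, and add the discs of radius $e^{-\sqrt{n_j}}$ around $Z$. This gives
$$
|\Sigma_j^1(K,b)|\le M_j^Ce^{25N_i}\exp(-n_j^{3/10})\le\exp(-n_j^{1/4})\le\exp(-M_j^\sigma)\,,
$$
and the induction is complete.

Finally, let $\cG$ be a compact subset of $\bigcap_j\cG_j$ of nearly the same measure. For $j_0$ large, Step 1 and (R1) give the stated estimates. Property (R5) persists because it is an open condition.
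\end{proof}

\section{Existence of quasi-periodic Stokes waves}

We use twice the following remark. Let $k,\tilde k$ be $C^1$ planar arcs with $|k'(\tau)\wedge\tilde k'(\tilde\tau)|\geq\gamma$ for all $\tau,\tilde\tau$. Then, for non-zero integers $m,\tilde m$ and measurable $\Sigma\subset\R^2$,
\begin{equation}\label{arcs}
\big|\{(\tau,\tilde\tau)\ |\ mk(\tau)+\tilde m\tilde k(\tilde\tau)\in\Sigma\}\big|\le|\Sigma|/\gamma\,.
\end{equation}
Indeed the Jacobian is at least $\gamma$, and the map is injective because every chord of an arc is parallel to one of its tangents.

No arc of the curve $\kk$ is straight. Otherwise $d$, which is analytic off the origin, would vanish on a half-line, against Lemma \ref{lem:mult}-$(iii)$. So $\kk$ and $\kk'$ take each direction on a countable set at most. Hence, on an open subset of $I^\nu$ of full measure,
\begin{equation}\label{generic}
\kk(s_i)\wedge\kk(s_l)\neq0\,,\qquad\kk'(s_i)\wedge\kk'(s_l)\neq0\qquad\forall i\neq l\,.
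\end{equation}

\begin{lemma}\label{lem:flat}{\bf (The flat family)}
There are compact sets $\cG^\circ\subset I^\nu$, of measure arbitrarily close to $|I^\nu|$, on which \eqref{generic} holds and over which $\lambda_j=0$, $u_j=0$ is a regular family with amplitudes $0$.
\end{lemma}

\begin{proof}
It suffices to work in finitely many closed cubes on which \eqref{generic} holds. Write $K^\circ:=K(s,0)$. Property (R1) is trivial. Property (R5) holds because $c\cdot\kk(s)=\omega(|s|)$ with $\omega'>0$, and because $K^\circ\ell=0$ forces two entries of $\ell$ to be non-zero. Since $b_j=0$ all the matrices are diagonal, and (R4) follows from Lemma \ref{lem:mult}-$(iii)$.

For (R2), suppose first that $\ell$ has two non-zero entries. By \eqref{arcs} and Lemma \ref{lem:mult}-$(iii)$, we have $|d(K^\circ\ell)|\geq M_j^{-2\nu-2}$ outside a set of measure $CM_j^{-\nu-1}$. If $\ell=me_i$ with $|m|\geq2$, then
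$$
d(K^\circ\ell)=1-m^2\omega(|s_i|)^2/\omega(|ms_i|)^2\,.
$$
This tends to $1$ as $|m|\to\infty$. For fixed $m$ it is analytic in $|s_i|>0$ and tends to $1-1/|m|$ at infinity, so it is non-zero almost everywhere. The first inequality in \eqref{nonres} fails on a set of measure $C/M_j$, by Lemma \ref{lem:trans}-$(ii)$. All these measures are summable over $\ell\in\Lambda_j$ and over $j$. So (R2) holds for all large $j$ on a compact set of nearly full measure.

Let $\bar u(a)$ be the sequence with amplitudes $a$ and all other coordinates zero. A product of two of its modes never has index $e_i$. Hence, at $a=0$,
\begin{equation}\label{taylor}
\uu_j(\lambda,a)=\bar u(a)+O(|a|^2)\,,\qquad\cE_{j,i}(\lambda,a)=d(k_i)+O(|a|^2)\,.
\end{equation}
Thus $\partial_\lambda\cE_j(0,0)={\rm diag}(2\tan\theta_i)$, where $\theta_i\neq0$ is the angle from $c$ to $\kk(s_i)$. This is (R3).
\end{proof}

\noindent
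{\bf Proof of Theorem \ref{thm:qp}.} Choose $\cG^\circ$ in Lemma \ref{lem:flat} with $|I^\nu\setminus\cG^\circ|<\delta/2$, and apply Proposition \ref{prop:main} with a sufficiently small tolerance. By \eqref{limit} and Lemma \ref{lem:wave}, the limit $(K,u)$ and its translates give Stokes waves of the form \eqref{eta} with Diophantine frequencies.

{\it Size of the corrections.} Whenever $a'=0$ is in the domain of $\uu_j$, uniqueness gives inductively $\uu_j(\lambda,0)=0$, and so \eqref{taylor} holds. The differences $\uu_j-\uu_{j-1}$ and $\cE_j-\cE_{j-1}$ then vanish to second order at $a'=0$.

Let $\lambda:=\lim\lambda_j$. For $j>j_0$, these differences at $(\lambda,a)$ are at most $Cr_j^{-3}e^{-2\sqrt{M_j}}|a|^2$. This follows from \eqref{incr} and \eqref{incrE}, directly if $|a|\geq r_j/8$ and by the Schwarz lemma otherwise. We sum over $j$ and use \eqref{taylor} for $j=j_0$. Since $\uu_j(\lambda,a)\to u$ and $\cE_j(\lambda,a)\to0$, we get
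\begin{equation}\label{size}
\|u-\bar u(a)\|_1+\max_i|d(k_i)|\le C|a|^2\,,
\end{equation}
where $C$ depends on $j_0$ but not on $a$. As $\lambda$ is small and $\tan\theta_i\neq0$, it follows that $|\lambda|\le C|a|^2$.

{\it Absence of periods.} Write $k_3=\alpha_1k_1+\alpha_2k_2$. The vectors $K\ell$ are distinct, so a period $x_0\neq0$ of $\eta$ satisfies $k_i\cdot x_0=2\pi m_i$ with $m_i\in\Z$. Then $(\alpha_1,\alpha_2)$ lies on one of the countably many lines $m_1\alpha_1+m_2\alpha_2=m_3$, $(m_1,m_2)\neq0$.

For the flat family, a variation of $(s_1,s_2)$ gives
$$
\dot\alpha_1\kk(s_1)+\dot\alpha_2\kk(s_2)=-\alpha_1\kk'(s_1)\dot s_1-\alpha_2\kk'(s_2)\dot s_2\,.
$$
By \eqref{generic}, the map $(s_1,s_2)\mapsto(\alpha_1,\alpha_2)$ is therefore locally bi-Lipschitz, uniformly on $\cG^\circ$. The same is true for $K$, which is close to $K^\circ$ in the Lipschitz norm. So periods occur only for a null set of $s$, which we remove by slightly shrinking $\cG$. \hfill$\square$
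\\[2mm]
{\bf Proof of Corollary \ref{cor}.} On the disc $|x|\le n$, approximate the integral within $1/n$ by a finite sum $\sum_{i\le\nu}a_i\cos(\kk(s_i^*)\cdot x+\vartheta_i)$, with $\nu\geq3$, $a_i>0$ and $\sum a_i\le|\mu|(I)+1$. The error stays below $2/n$ for $s$ in a neighborhood of $s^*$ in $I^\nu$. Apply Theorem \ref{thm:qp} with $\delta$ smaller than the measure of this neighborhood, and with amplitudes $\varepsilon_na$ for $\varepsilon_n$ small enough. \hfill$\square$

\section{Existence of almost periodic Stokes waves}\label{sec:ap}

Write $s=(s',s_\nu)$. A regular family is {\it extendable} if $|\cG|>0$, $a_\nu=0$, and:
\begin{itemize}
\item[(P1)] $u_j$ and the first $\nu-1$ components of $\lambda_j$ depend only on $s'$;
\item[(P2)] the tangent $\dot k:=\lim_j\partial_{s_\nu}(K_je_\nu)$ satisfies, for some $\gamma>0$,
$$
|\dot k(s',\tau)\wedge\dot k(s',\tilde\tau)|\geq\gamma|\tau-\tilde\tau|\qquad\forall\,(s',\tau),(s',\tilde\tau)\in\cG\,.
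$$
\end{itemize}

\begin{lemma}\label{lem:ext}
In Proposition \ref{prop:main}, if the given family is extendable, $a_\nu=0$ and $\delta$ is small, then the new family is extendable.
\end{lemma}

\begin{proof}
Property (P2) is stable under perturbations that are small in the Lipschitz norm. We check (P1) inductively in Step 3. If $a'_\nu=0$, then $\uu_j(\lambda,a')$ is supported in $\{\ell_\nu=0\}$, where the equations do not involve $k_\nu$. By uniqueness $\uu_j(\lambda,a')$ is independent of $(s_\nu,\lambda_\nu)$, and so are the first $\nu-1$ bifurcation equations. The matrix $\partial_\lambda\cE_j$ is thus block triangular, and these equations determine the first $\nu-1$ components of $\lambda_j$.
\end{proof}

\begin{proposition}\label{prop:dup}{\bf (Duplication)}
Given an extendable family over $\cG\subset I^\nu$, put
$$
\hat\lambda_j(s',s_\nu,s_{\nu+1}):=\big(\lambda_j(s',s_\nu),\ \lambda_{j,\nu}(s',s_{\nu+1})\big)\,,\qquad\hat u_j:=u_j\,,\qquad\hat a:=(a,0)\,,
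$$
where $u_j$ is extended by zero to $\Z^{\nu+1}$. This is an extendable family with $\nu+1$ modes over a compact subset of
$$
\hat\cG:=\{(s',s_\nu,s_{\nu+1})\ |\ (s',s_\nu)\in\cG,\ (s',s_{\nu+1})\in\cG\}\,.
$$
\end{proposition}

\begin{proof}
By Fubini $|\hat\cG|>0$. We restrict $\hat\cG$ to a compact subset of positive measure on which $s_\nu\neq s_{\nu+1}$. A hat denotes the objects with $\nu+1$ modes. Properties (R1), (P1), (P2) are clear.
\\[1mm]
{\sc Step 1 (R5).} By (P1), for $l=\nu,\nu+1$ the derivative of $\hat K\ell$ with respect to $s_l$ is $\ell_l\,\dot k(s',s_l)$. Suppose that for some $w\in\R^2\setminus\{0\}$ and real $\ell\neq0$ all the derivatives of $w\cdot\hat K\ell$ vanish. By (P2), one of $\ell_\nu,\ell_{\nu+1}$ is zero. Then (R5) for the given family, at $(s',s_{\nu+1})$ or at $(s',s_\nu)$, shows that $w\neq c$ and $\hat K\ell\neq0$. This is (R5).
\\[1mm]
{\sc Step 2 (R4).} Let $K'_j$ consist of the first $\nu-1$ wave vectors, and let $L'(\xi):=L(K_j',b_j;\xi)$, a matrix on $\Z^{\nu-1}$. It depends only on $s'$. Since $b_j$ is supported in $\Z^{\nu-1}$,
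\begin{equation}\label{blocks}
L(\hat K_j,b_j;\xi)=\bigoplus_{m,\tilde m\in\Z}L'(\xi+mk_\nu+\tilde mk_{\nu+1})\,.
\end{equation}
The matrices of the given family split in the same way. For each $s'$ fix one point $(s',\tau_0)\in\cG$, and let $\Sigma_i$ be the set $\Sigma_i^1(K_i,b_i)$ at that point. Looking at the block $\ell_\nu=0$, we see that each $\xi\notin\Sigma_i$ is $(i,1)$-regular for $(K_i',b_i)$. Here we keep the side lengths $n_i,N_i$ of the given family.

Let $i$ be the largest index with $N_i\le\hat n_j^{1/2}$, so that $\gamma j\le i<j$. Suppose that $\xi+\hat K_j\ell\notin\Sigma_i$ for all $|\ell|\le\hat n_j$. By \eqref{close} and Lemma \ref{lem:stab}, these points are $(i,2)$-regular for $(K_j',b_j)$. We apply Lemma \ref{lem:paste}-$(i)$ to each block of \eqref{blocks} in a cube of side $\hat n_j$. It shows that $\xi$ is $(j,1)$-regular for $(\hat K_j,b_j)$. Hence
$$
|\hat\Sigma^1_j|\le M_j^C\exp(-M_i^\sigma)\le\exp(-M_j^{\hat\sigma})\qquad\text{for some }\hat\sigma>0\,.
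$$
{\sc Step 3 (R2).} By Step 1 and Lemma \ref{lem:trans}-$(ii)$, the first inequality in \eqref{nonres}, with $\nu+1$ in place of $\nu$, holds outside a set of measure $C/M_j$.

The matrix $\hat\cL_j$ splits as in \eqref{blocks}. Its blocks with $\tilde m=0$ or $m=0$ are blocks of $\cL_j$ at $(s',s_\nu)$ or $(s',s_{\nu+1})$. Their inverses are bounded by $e^{j^p}$.

For the other blocks put $i:=j'$. Fix $s'$ and $\ell\in\hat\Lambda_j$ with $\ell_\nu\ell_{\nu+1}\neq0$. Cover the section of $\hat\cG$ by $Cr_i^{-2}$ squares of side $r_i/4$. By (P2), we can apply \eqref{arcs} on each square to $(s_\nu,s_{\nu+1})\mapsto\hat K_i\ell$. Summing over $\ell$ and integrating in $s'$, we find that all these points $\hat K_i\ell$ avoid $\Sigma_i$, outside a set of parameters of measure $M_j^Ce^{-j^3}$.

By \eqref{close} and Lemma \ref{lem:stab}, the points $\hat K_{j-1}\ell$ are then $(i,2)$-regular for $(K'_{j-1},b_{j-1})$. Lemma \ref{lem:paste}-$(i)$, with $\rho=\rho_{j-1}$ and $\rho'=\rho_j$, bounds the inverses of these blocks at $(\hat K_{j-1},b_{j-1})$ by $\frac12e^{j^p}$. By (R1) and \eqref{lip}, the bound $e^{j^p}$ holds at $(\hat K_j,b_j)$.

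The removed measures are summable in $j$. So (R2) holds with a larger $p$, for all large $j$, on a compact set of positive measure.
\\[1mm]
{\sc Step 4 (R3).} The sequence $u_j$ clearly solves the new range equation. By uniqueness, for $a'_{\nu+1}=0$ the function $\hat\uu_j$ is $\uu_j$ at $(s',s_\nu)$. For $a'_\nu=0$ it is $\uu_j$ at $(s',s_{\nu+1})$, up to relabeling the last mode. So, at $\hat a$, the first $\nu$ components of $\hat\cE_j$ are $\cE_j$ at $(s',s_\nu)$, and the last is $\cE_{j,\nu}$ at $(s',s_{\nu+1})$. They all vanish at $\hat\lambda_j$.

Inverting $\partial_{\hat\lambda}\hat\cE_j$ amounts to solving two block triangular systems of the given family, which share their first $\nu-1$ equations and unknowns. The inverse is therefore uniformly bounded.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:ap}.} Take the flat family with three modes, restricting $s_3$ to a short interval on which the curvature of $\kk$ does not vanish. This family is extendable. Proposition \ref{prop:main} and Lemma \ref{lem:ext} give an extendable family with amplitudes $(a_1,a_2,0)$, where $a_1=a_2>0$ is as small as we wish. Its limit satisfies \eqref{size}, whose proof did not require the amplitudes to be non-zero.

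Suppose we have an extendable family over $\cG^\nu\subset I^\nu$, with amplitudes $(a_1,\dots,a_{\nu-1},0)$ and limit $(K^\nu,u^\nu)$. Let $\delta_\nu>0$. We duplicate the family by Proposition \ref{prop:dup}, and then apply Proposition \ref{prop:main} and Lemma \ref{lem:ext}. We obtain an extendable family over $\cG^{\nu+1}\subset\cG^\nu\times I$, with amplitudes $(a_1,\dots,a_\nu,0)$, such that
$$
0<a_\nu\le\delta_\nu\,,\qquad\max_{i\le\nu}|k_i^{\nu+1}-k_i^\nu|+\|u^{\nu+1}-u^\nu\|_1\le\delta_\nu\,.
$$
We choose $\delta_\nu\le2^{-\nu}a_1^2$, decreasing so fast that for every $\nu$
\begin{equation}\label{tail}
|c|\,\nu^2\sum_{m\geq\nu}\delta_m<\min\big\{|c\cdot K^\nu(s)\ell|\ \big|\ s\in\cG^\nu,\ \ell\in\Z^\nu,\ 0<|\ell|\le\nu\big\}\,.
\end{equation}
This is possible because the minimum is positive, by \eqref{limit}.

The sets $\cG^\nu$ are compact and non-empty, and each projects into the previous one. So there is a sequence $(s_i)_{i\geq1}$ with $(s_1,\dots,s_\nu)\in\cG^\nu$ for all $\nu$. Along it $k_i^\nu\to k_i$ and $u^\nu\to u$ in $\|\cdot\|_1$. By \eqref{tail}, $c\cdot K\ell\neq0$ for every finitely supported $\ell\neq0$. We can thus pass to the limit in each coefficient of \eqref{F}, and we obtain $F(K,u)=0$.

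Lemma \ref{lem:wave} gives Stokes waves of the form \eqref{eta}, with $|k_i|=|s_i|$ and with amplitudes $a_i$. We have $\sum a_i\le3a_1$, the remaining coefficients add up to at most $Ca_1^2$, and $k_1\not\parallel k_2$ for small $a_1$. Finally $|K\ell|\le C\nu|\ell|$ on $\Z^\nu$, with $C$ independent of $\nu$. Hence, for every $n$,
$$
\sum_\ell|K\ell|^n\|u_\ell\|\le C_n\Big(1+\sum_\nu\nu^n\delta_\nu\Big)<\infty\,,
$$
and $\eta$ is smooth. \hfill$\square$

\end{document}
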